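\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem*{main}{Main result}
\newcommand{\alin}[1]{\medskip\refstepcounter{subsubsection}\noindent\textbf{\thesubsubsection}\ \textit{#1.} ---\ }
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\OF}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
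\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\title{Local character expansions of $p$-adic groups in arbitrary characteristic and reduction to depth zero of germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a connected reductive group over a non-archimedean local field $F$ with residue field of order $q$ and characteristic $p$. Let $V$ be an irreducible smooth representation of $\G(F)$ over an algebraically closed field of characteristic other than $p$. With no hypothesis on $\G$, $F$ or $p$, we attach to $V$ an invariant distribution on the nilpotent cone that computes the multiplicities in $V$ of characters of small congruence subgroups. This is a form of the local character expansion of Howe and Harish-Chandra that holds in every characteristic. It implies that the dimension of the vectors fixed by the $n$-th congruence subgroup is eventually a polynomial in $q^n$, for $n$ of fixed parity.

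When $\G$ is tamely ramified and $p$ is a torsion prime of neither $\G$ nor $\hat\G$, we prove that the expansion holds on the whole domain conjectured by Hales, Moy and Prasad. On this domain, $V$ has the same character as a rational combination of depth-zero representations. For split adjoint groups we show that the conjectured domain is too large at every bad prime.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a connected reductive group $\G$ over a non-archimedean local field $F$, whose residue field has order $q$ and characteristic $p$, and write $G=\G(F)$. Representations are smooth, with coefficients in an algebraically closed field $C$ of characteristic different from $p$. Let $K_1\supset K_2\supset\cdots$ be the congruence subgroups of a special parahoric subgroup $K$. In rough form, we prove the following.

\begin{main}[Take 1]
Let $V$ be an irreducible representation of $G$ with $V^{K_m}\neq0$. There are polynomials $P_0,P_1$ with rational coefficients such that
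\[\dim V^{K_n}=P_{n\bmod 2}(q^n)\qquad\text{for all }n\geq cm,\]
where $c$ depends only on $\dim\G$. Their common degree is half the dimension of a nilpotent orbit. If $\G$ is tamely ramified, $p$ is a torsion prime of neither $\G$ nor $\hat\G$, and $V$ has depth $r$, then some rational combination of depth-zero representations of $G$ has the same character as $V$ on every Moy--Prasad subgroup $G_{x,r+}$.
\end{main}

Dat and Fintzen \cite{DF} showed that, for tame groups and $p$ prime to the order of the Weyl group, each block of smooth $\overline\Z[\frac1p]$-representations is equivalent to the depth-zero block of a twisted Levi subgroup. An equivalence of categories does not say how large a representation is, nor what its character looks like. For complex representations and $\operatorname{char}F=0$, these questions are answered near the identity by the local character expansion. Its proof uses the exponential map and the finiteness of the number of nilpotent orbits. Neither is available in general when $\operatorname{char}F=p$.

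We start from the tool that replaces Hecke algebras in \cite{DF}, namely coefficient systems on the Bruhat--Tits building. They express $\dim V^{K_n}$ as an Euler characteristic, which is a sum of piecewise exponential terms over a Weyl chamber. We deduce a linear recurrence in $n$ that depends only on $\dim\G$ and $q$. Running this recurrence backwards produces an invariant distribution on the nilpotent cone, without any exponential map. Moreover, finitely many terms determine the whole sequence, so a single field of characteristic $0$ close to $F$ controls all $n$ at once.

\medskip
\textbf{Expansions.} The precise statement uses the following objects.
\begin{itemize}
\item $L\subset\g=\operatorname{Lie}(\G)(F)$ is the Lie algebra of the parahoric group scheme of $K$, and $L^\bullet=\{X\in\g^*:\langle X,L\rangle\subset\varpi\OF\}$. Through the canonical isomorphism $K_n/K_{2n}\simeq\varpi^nL/\varpi^{2n}L$, each $X\in\varpi^{-2n}L^\bullet$ defines a character $\chi_X=\psi(\langle X,\cdot\rangle)$ of $K_n$. It depends only on $X+\varpi^{-n}L^\bullet$.
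\item $\Nil\subset\g^*$ is the union of the annihilators of the Lie algebras of the minimal parabolic $F$-subgroups. It is a closed $G$-stable cone.
\item A distribution $\mu$ on $\g^*$ is \emph{homogeneous of degree $d$} if $\mu(\varpi^{-2}\Omega)=q^{2d}\mu(\Omega)$ for all compact open sets $\Omega$. We let $\mathcal D$ be the set of half-dimensions of the nilpotent orbits in the complex Lie algebra of the same type as $\G$.
\item $\Theta_V$ is the character of $V$. When $\operatorname{char}C>0$ it is the Brauer character, defined on open pro-$p$ subgroups.
\item A \emph{torsion prime} of $\G$ is, as in \cite{DF}, a prime that is bad for $\G$ or divides $|\pi_1(\G_{\rm der})|$. A \emph{mock logarithm} is an equivariant substitute $\kappa:G_{0+}\to\g$ for the logarithm, see \ref{mockdef}.
\end{itemize}

\begin{main}[Take 2]
Let $V$ be a representation of $G$ of finite length, all of whose irreducible subquotients have non-zero $K_m$-fixed vectors and depth at most $r$.
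\begin{enumerate}
\item There is a unique finite sum $\mu_V$ of homogeneous distributions on $\g^*$ such that
\[\dim V^{K_n,\chi_X}=\mu_V(X+\varpi^{-n}L^\bullet)\]
for all $j\geq0$, $n\geq c(m+j)$ and $X\in\varpi^{-n-j}L^\bullet$. Here $c$ depends only on $\dim\G$. The distribution $\mu_V$ is $G$-invariant, $\Z[\frac1p]$-valued and supported on $\Nil$, and its degrees lie in $\mathcal D$.
\item Assume that $\G$ is tamely ramified and that $p$ is a torsion prime of neither $\G$ nor $\hat\G$. Then mock logarithms exist, and each of them satisfies
\[\Theta_V=\hat\mu_V\circ\kappa\quad\text{on }G_{r+}=\textstyle\bigcup_xG_{x,r+}.\]
\item Under the same assumptions, there is a rational combination $W$ of irreducible complex representations of depth zero with $\Theta_V=\Theta_W$ on $G_{r+}$.
\item Assume that $\G$ is split adjoint and that $p$ is bad for $\G$. Then there is a complex combination $W$ of complex representations of depth zero such that $\mu_W=0$ and $\Theta_W\neq0$ on $G_{0+}$. If $\operatorname{char}F=0$, then $\Theta_W$ vanishes near the identity.
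\end{enumerate}
\end{main}

We add some comments on the hypotheses and on the location of the proofs.
\begin{itemize}
\item Part i) has no hypothesis on $\G$, $F$ or $p$. It is Theorem \ref{thmA}. The first assertion of Take 1 follows from it, see Corollary \ref{growth}.
\item Part ii) is Theorem \ref{thmB}, and part iii) is Theorem \ref{depthzero}. Their hypotheses are those under which the equivalences of \cite{DF} are constructed, except that $p=2$ is not excluded. They cover tame classical groups $\mathrm{Sp}_{2n}$, $\mathrm{SO}_n$, $\mathrm U_n$ for all odd $p$, and $E_8$ for $p\geq7$.
\item Part iv) is Theorem \ref{bad}. Together with ii), it settles the conjecture of Hales, Moy and Prasad \cite{MP} for split adjoint simple groups not of type $A$. The expansion extends to $G_{r+}$ for all representations of every depth $r$ if and only if $p$ is good.
\item Outside the hypotheses of ii), and when $\operatorname{char}F=p$, we test $\Theta_V$ only against the characters of $K_n$ that appear in i). We do not obtain an identity of distributions near the identity in that case, and we do not know whether $\mu_V$ determines the germ of $\Theta_V$.
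\end{itemize}

\textbf{Earlier work.} For $\operatorname{char}F=0$ and $C=\C$, the local character expansion is due to Howe \cite{Ho} for $\GL_n$ and to Harish-Chandra \cite{HC} in general. In that case $\mu_V$ is the usual sum $\sum c_O(V)\mu_O$ of nilpotent orbital integrals. The range in i), which does not depend on the ramification of $F$, seems to be new even there.
\begin{itemize}
\item For $\operatorname{char}F=p$, expansions were obtained by Rodier \cite{Ro} for $\GL_n$, by Lemaire \cite{Le1,Le2} for inner forms of $\GL_n$ and $\SL_n$, and by DeBacker \cite{De} for $p$ large. They are the input to the local integrability results of Cluckers, Gordon and Halupczok \cite{CGH} and of Tsai \cite{Ts}.
\item Vign\'eras and Waldspurger \cite{VW} studied expansions of $C$-valued characters. Henniart and Vign\'eras \cite{HV1,HV2} proved polynomial growth over arbitrary coefficient fields for $\GL_n(D)$ and $\SL_2$, and wrote germs of these groups as germs of explicit virtual representations. For arbitrary $\G$ and $p$, the best result known to us is the upper bound for $\dim V^{K_n}$ of Meyer and Solleveld \cite{MS2}.
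\item The conjecture of Hales, Moy and Prasad was proved by Waldspurger \cite{Wa} in special cases and by DeBacker \cite{De} for $p$ large.
\end{itemize}
Several of our arguments adapt known ideas. The Euler characteristic in \ref{localization} comes from \cite{SS,MS1,MS2}. Transfer to close fields is Kazhdan's method \cite{Ka2}, in the form given by Ganapathy \cite{Ga1,Ga2}. The argument of \ref{rays} is modelled on those of Kawanaka \cite{Kaw}, M\oe glin--Waldspurger \cite{MW} and Barbasch--Moy \cite{BM}. The argument of \ref{descent} is a version, on the group, of the descent and recovery of \cite{Ho,Wa,De}.

\subsection{Notation}

\begin{itemize}
\item $\OF$ is the ring of integers of $F$, $\varpi$ a uniformizer, of valuation $1$, and $k$ the residue field. The additive character $\psi$ of $F$ is trivial on $\varpi\OF$ and non-trivial on $\OF$. We fix an identification of the $p$-power roots of unity of $C$ and of $\C$.
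\item $\B$ is the reduced building, and $G_x$ is the stabilizer of $x\in\B$. The parahoric group scheme $\mathcal G$ of $K$ is attached to a special vertex $o$. We fix a maximal split torus $\mathbf S$ whose apartment $\A$ contains $o$, and take $o$ as origin. For $\lambda\in X_*(\mathbf S)$, the element $t_\lambda=\lambda(\varpi)^{-1}$ translates $\A$ by $\lambda$.
\item $G_{x,s}$, $\g_{x,s}$, $\g^*_{x,s}$ are the Moy--Prasad filtrations, with $\g^*_{x,-s}=(\g_{x,s+})^\bullet$. On tori we use the minimal congruent filtration, so that $K_n=G_{o,n}$; see \cite{Yu} and \cite[Ch.~13]{KP}. We put $G_s=\bigcup_xG_{x,s}$.
\item A \emph{test measure} is a locally constant, compactly supported complex measure. Distributions on $G$ are linear forms on test measures, and distributions on $\g^*$ are linear forms on $C_c^\infty(\g^*)$. The Fourier transform of a test measure $\phi$ on $\g$ is $\hat\phi(X)=\int\psi(\langle X,Y\rangle)\,\phi(dY)$.
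\item Representations of finite length are admissible \cite[II.2.8]{Vi}. The restriction of such a $V$ to an open pro-$p$ subgroup $J$ lifts to a complex representation with the same multiplicities. The characters of these lifts glue to a $G$-invariant distribution $\Theta_V$ on the union of all $J$. If $e_\chi$ is the idempotent of a character $\chi$ of $J$, then $\Theta_V(e_\chi)$ is the dimension of the $\chi$-eigenspace $V^{J,\chi}$.
\end{itemize}

\section{From representations to nilpotent distributions}

In this section $\G$, $F$ and $p$ are arbitrary. We say that a sequence $(\nu_n)$ \emph{satisfies} a polynomial $\Delta=\sum\Delta_iw^i$ if $\sum_i\Delta_i\nu_{n-i}=0$ whenever all terms are defined.

\subsection{Lattice points in polyhedra}

We need a standard rationality statement, together with a bound on the numerator.

\begin{lemma}\label{polyhedra}
Let $\ell_1,\dots,\ell_N$ be integral linear forms on $\Z^k$ such that the real cone $\{\ell_i\geq0\ \forall i\}$ contains no line. Let $\mathcal V$ be the set of primitive generators of its extreme rays. There is a constant $c$ such that, for all $B\geq1$ and all integers $b_i$ with $|b_i|\leq B$, the set $Q=\{z\in\Z^k:\ell_i(z)\geq b_i\ \forall i\}$ has the following property: the series
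\[\prod_{v\in\mathcal V}(1-x^v)\cdot\sum_{z\in Q}x^z\]
involves only monomials $x^z$ with $|z|\leq cB$.
\end{lemma}

\begin{proof}
The coefficient of $x^z$ is $\sum_{J\subset\mathcal V}(-1)^{|J|}1_Q(z-v_J)$, where $v_J=\sum_{v\in J}v$. Suppose that some $z-v_J$ lies in $Q$. The vertices of the real polyhedron have size $O(B)$ by Cramer's rule, so $z=z_0+\sum_vt_vv$ with $|z_0|=O(B)$ and $t_v\geq0$. If $|z|/B$ is large, then $t_v/B$ is large for some $v$. For each $i$, either $\ell_i(v)=0$, or $\ell_i(z-v_J)\geq b_i$ for all $J$. Hence the terms indexed by $J$ and $J\sqcup\{v\}$ cancel.
\end{proof}

\subsection{Localization on the building}\label{localization}

\alin{Coordinates}
Let $P\supset S$ be a minimal parabolic subgroup, $\Phi^+$ its set of roots, and $\mathcal C\subset\A$ the closed dominant chamber. Let $N$ be the unipotent radical of the opposite parabolic subgroup. The group $P\cap K$ fixes $\mathcal C$, and $N\cap G_y\subset K$ for $y\in\mathcal C$. We have $L=L_N\oplus L_P$ and $K_n=(N\cap K_n)(P\cap K_n)$. Choose a basis $(e_i)$ of $L_N$ made of $\mathbf S$-eigenvectors, of weights $-a_i$, and put $2\rho=\sum_ia_i$.

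The closure of $N$ in $\mathcal G$ is smooth, and a regular cocharacter of $\mathbf S$ grades its coordinate ring positively. Lifting a homogeneous basis of its cotangent space gives an $\mathbf S$-equivariant isomorphism of $\OF$-schemes $\epsilon$ from $L_N$ onto this closure, with $\epsilon(0)=1$ and with differential the identity. It maps $\varpi^nL_N$ onto $N\cap K_n$ and preserves the normalized Haar measures. For $X\in\varpi^{-2n}L^\bullet$ and $x\in\varpi^nL_N$ we have $\chi_X(\epsilon(x))=\psi(\langle X,x\rangle)$.

\begin{prop}\label{recurrence}
There are a constant $c\geq1$ depending only on $\dim\G$, and a polynomial $\Delta\in\Z[\frac1p][w]$ depending only on $\dim\G$ and $q$, whose constant and leading coefficients are units, with the following property. Let $V$ be irreducible with $V^{K_m}\neq0$, let $j\geq0$ and $Y\in\varpi^{-j}L^\bullet$. Then the sequence
\[\nu_n(Y)=\dim V^{K_n,\chi_{\varpi^{-n}Y}},\qquad n\geq c(m+j),\]
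satisfies $\Delta$. It vanishes if $Y+L^\bullet$ does not meet $\Nil$.
\end{prop}

\begin{proof}
\emph{Step 1: an Euler characteristic.} As $m$ is an integer, $G_{x,m+}$ depends only on the facet $\tau$ containing $x$. Put $V_\tau=V^{G_{\tau,m+}}$. The idempotents of the groups $G_{x,m+}$, for $x$ a vertex, form a consistent system in the sense of \cite[\S2]{MS1}. The verification there is done root by root, so it does not depend on the filtration chosen on tori. By \cite[Thm.~2.4]{MS1}, for every convex subcomplex $\Sigma\subset\B$, the cellular chain complex of $\Sigma$ with coefficients $(V_\tau)$ is a resolution of $V_\Sigma=\sum_{\tau\subset\Sigma}V_\tau$.

For $R\geq1$ let $\Sigma_R$ be the fixed point set of $K_R$ in $\B$. These are finite, convex, $K$-stable subcomplexes that exhaust $\B$. Put
\[\nu_{R,n}=\dim(V_{\Sigma_R})^{K_n,\chi_{\varpi^{-n}Y}}.\]
Since $V$ is admissible and is generated by $V_o\neq0$, we have $\nu_{R,n}=\nu_n(Y)$ for $R$ large in terms of $n$.

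Let $f_\tau$ be the Brauer character of $V_\tau$ on the pro-$p$ elements of the pointwise stabilizer $G_\tau$, extended by zero outside $G_\tau$. The chamber $\mathcal C$ is a strict fundamental domain for $K$, and an element of $K$ that stabilizes a facet fixes it. Taking eigenspaces under the pro-$p$ group $K_n$ is exact. The formula for induced characters therefore gives
\begin{equation}\label{euler}
\nu_{R,n}=\sum_{\tau\subset\mathcal C\cap\Sigma_R}(-1)^{\dim\tau}\,[K:K\cap G_\tau]\int_K\mathcal I(\tau,n,gY)\,dg,
\end{equation}
where all Haar measures have volume $1$ and
\[\mathcal I(\tau,n,Y)=\int_{K_n}f_\tau(h)\,\chi_{\varpi^{-n}Y}(h)^{-1}\,dh.\]
The integral over $K$ in \eqref{euler} is a finite average, independent of $n$, over $\varpi^{-j}L^\bullet/L^\bullet$.

\emph{Step 2: the facets.} Let $\omega_1,\dots,\omega_l$ be the smallest positive multiples of the fundamental coweights that lie in the coroot lattice. The set $\Pi=\sum_i[0,1)\,\omega_i$ is a union of facets, because $o$ is special. Each facet of $\mathcal C$ is uniquely $\tau=\sigma+\lambda$, with $\sigma\subset\Pi$ a facet and $\lambda=\sum\lambda_i\omega_i$, $\lambda_i\in\Z_{\geq0}$. Let $c_0$ be an integer larger than all values of roots on $\Pi$, and put $m'=m+c_0$ and $B=m'+j$. Then $K_{m'}\subset G_{\sigma,m+}$ for all $\sigma\subset\Pi$.

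The group $K_R$ fixes $\sigma+\lambda$ if and only if each of its negative root subgroups does. This is a system of inequalities
\begin{equation}\label{trunc}
R-a(\lambda)\geq b_{a,\sigma}\qquad(a\in\Phi^+)
\end{equation}
with integers $0\leq b_{a,\sigma}\leq c_0$.

Let $y\in\sigma+\lambda$, and let $P_y$ and $N_y$ be the parabolic and unipotent subgroups whose roots satisfy $a(y)\geq0$ and $a(y)<0$ respectively. They depend only on $\sigma$ and on the set $I(\lambda)=\{i:\lambda_i>0\}$. We have $K\cap G_y=(N_y\cap G_y)(P_y\cap K)$, and conjugation by $t_\lambda$ multiplies volumes in $N_y$ by $q^{-2\rho(\lambda)}$. Hence
\begin{equation}\label{index}
[K:K\cap G_{\sigma+\lambda}]=\gamma(\sigma,I(\lambda))\,q^{2\rho(\lambda)}
\end{equation}
for some constants $\gamma(\sigma,I)$.

\emph{Step 3: the integrals.} Let $n\geq B$. We have $f_{\sigma+\lambda}(h)=f_\sigma(t_\lambda^{-1}ht_\lambda)$. Write $h=\epsilon(\varpi^nx)b$ with $x\in L_N$ and $b\in P\cap K_n$. Since $\lambda$ is dominant, $t_\lambda^{-1}bt_\lambda$ lies in $K_n\subset G_{\sigma,m+}$. So $f_{\sigma+\lambda}(h)$ does not depend on $b$.

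It follows that $\mathcal I(\sigma+\lambda,n,Y)$ vanishes unless $\chi_{\varpi^{-n}Y}$ is trivial on $P\cap K_n$, that is, unless $Y\in L_P^\perp+L^\bullet$, where $L_P^\perp\subset\g^*$ is the annihilator of $L_P$. This proves the last assertion of the proposition. When $Y\in L_P^\perp+L^\bullet$, we get
\begin{equation}\label{integral}
\mathcal I(\sigma+\lambda,n,Y)=\int_{L_N}f_\sigma\circ\epsilon\Big(\sum_i\varpi^{n-a_i(\lambda)}x_ie_i\Big)\,\psi\Big(-\sum_iY_ix_i\Big)\,dx,
\end{equation}
with $Y_i=\langle Y,e_i\rangle$.

The function $f_\sigma\circ\epsilon$ is supported on $L_N$ and invariant under $\varpi^{m'}L_N$. It is thus a linear combination of characteristic functions of boxes $\prod_i(\xi_i+\varpi^{m'}\OF)$ with $\xi_i\in\OF$. For such a box, \eqref{integral} equals $\prod_ig_i(a_i(\lambda)-n)$, where
\[g_i(z)=\int_{\OF}1_{\xi_i+\varpi^{m'}\OF}(\varpi^{-z}x)\,\psi(-Y_ix)\,dx.\]
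The function $g_i$ is constant for $z\leq-m'$. For $z\geq j$ it equals $q^{-z-m'}$, since $\psi(Y_ix)=1$ on $\varpi^j\OF$. So $g_i$ is a linear combination of $1_{z\leq-B}$, of $q^{-z}1_{z\geq B}$, and of the functions $1_{z=b}$ with $|b|<B$.

\emph{Step 4: the generating series.} Put $Z(u,w)=\sum_{R\geq1,\,n\geq B}\nu_{R,n}u^Rw^n$. By \eqref{euler}--\eqref{integral}, it is a linear combination of series
\[\sum_{(\lambda,R,n)\in Q}q^{\ell(\lambda,n)}u^Rw^n.\]
Here $\ell$ is one of the forms $2\rho(\lambda)-\sum_{i\in J}(a_i(\lambda)-n)$, for $J$ a set of indices. The set $Q$ is defined by inequalities on the forms $\lambda_i$, $R$, $n$, $R-a(\lambda)$ and $a(\lambda)-n$, with constants of absolute value at most $B$. These inequalities include $\lambda_i\geq0$, $R\geq1$, $n\geq B$ and \eqref{trunc}. Thus Lemma \ref{polyhedra} applies, and each extreme ray $v$ has $R(v),n(v)\geq0$, not both zero.

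There are finitely many relative root systems with multiplicities for a given $\dim\G$. So all these linear forms lie in a finite set depending only on $\dim\G$, and $B\leq(1+c_0)(m+j)$ with $c_0$ bounded in terms of $\dim\G$. Let $D_0(u)$, resp.\ $D_1(u,w)$, be the product of the factors $1-q^{\ell(v)}u^{R(v)}w^{n(v)}$ with $n(v)=0$, resp.\ $n(v)>0$, over all possible pairs $(\ell,v)$. By the lemma, $D_0D_1Z$ is a polynomial of degree $O(B)$ in $w$. As $D_0$ is invertible in $\C[[u]]$, the series $D_1\cdot(1-u)Z$ also has degree $O(B)$ in $w$.

The coefficient of $w^n$ in $(1-u)Z$ is a polynomial in $u$, whose value at $u=1$ is $\nu_n(Y)$. Therefore $D_1(1,w)\sum_{n\geq B}\nu_n(Y)w^n$ is a polynomial of degree $O(B)$. We take $\Delta=D_1(1,w)$.
\end{proof}

\subsection{The distribution $\mu_V$}

\alin{Idempotents attached to compact open sets}\label{idempotents}
By a \emph{chart} we mean a local analytic isomorphism $\eta$ from $\g$ to $G$ with $\eta(0)=1$ and with differential the identity. Let $\Omega\subset\g^*$ be compact open. The test measure on $\g$ whose Fourier transform is $1_{\varpi^{-n}\Omega}$ is supported on $\varpi^{n-i}L$ and invariant under $\varpi^{n+i}L$, for some $i$ independent of $n$. For $n$ large, let $e_n(\Omega)$ be its image under $\eta$.

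Two charts differ by terms of order at least two, so they give the same $e_n(\Omega)$ for $n$ large. Conjugation by $g\in G$ turns a chart into a chart. Hence, for $n$ large in terms of $\Omega$ and $g$,
\[g\,e_n(\Omega)\,g^{-1}=e_n(g\Omega),\qquad e_{n+1}(\Omega)=e_n(\varpi^{-1}\Omega),\]
and $e_n(\Omega)$ is additive in $\Omega$. Finally, $e_n(Y+L^\bullet)$ is the idempotent of the character $\chi_{\varpi^{-n}Y}$ of $K_n$.

\alin{Construction}\label{construction}
Let $V$ be irreducible. Every $\Omega$ is a disjoint union of sets $\varpi^i(Y+L^\bullet)$. By Proposition \ref{recurrence}, the sequence of integers $\Theta_V(e_n(\Omega))$ eventually satisfies $\Delta$. Since the extreme coefficients of $\Delta$ are units, there is a unique sequence $(\tilde\nu_n(\Omega))_{n\in\Z}$ in $\Z[\frac1p]$ that satisfies $\Delta$ and agrees with it for $n$ large. We define
\[\mu_V(\Omega)=\tilde\nu_0(\Omega).\]
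By uniqueness of the extension and \ref{idempotents}, $\mu_V$ is additive and $G$-invariant, and $\mu_V(\varpi^{-n}\Omega)=\tilde\nu_n(\Omega)$ for all $n\in\Z$. By Proposition \ref{recurrence}, it is supported on $\Nil$, and
\begin{equation}\label{range}
\nu_n(Y)=\mu_V\big(\varpi^{-n}(Y+L^\bullet)\big)\quad\text{for }Y\in\varpi^{-j}L^\bullet,\ n\geq c(m+j).
\end{equation}
We extend $V\mapsto\mu_V$ by linearity to representations of finite length and to their linear combinations.

\subsection{Homogeneity}

\alin{Close fields}\label{close}
We use the following theorem of Ganapathy \cite{Ga1}, \cite[Thm.~4.1]{Ga2}, due to Kazhdan \cite{Ka2} for split groups. Suppose $\operatorname{char}F=p$ and let $n_1\geq1$. Then there exist:
\begin{itemize}
\item a local field $F'$ of characteristic $0$ and a ring isomorphism $\OF/\varpi^{n_1}\simeq\OF'/\varpi'^{n_1}$ that sends $\varpi$ to a uniformizer $\varpi'$;
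\item a connected reductive $F'$-group $\G'$ with the same absolute root datum as $\G$, a special parahoric group scheme $\mathcal G'$ of $\G'$, and an isomorphism between the reductions of $\mathcal G$ and $\mathcal G'$ over this ring;
\item a bijection $K_{n_1}\backslash G/K_{n_1}\to K'_{n_1}\backslash G'/K'_{n_1}$ that extends the resulting isomorphism $K/K_{n_1}\simeq K'/K'_{n_1}$ and induces an isomorphism of Hecke algebras.
\end{itemize}
The structure constants in the basis of double cosets are integers, so the Hecke algebras over $C$ are isomorphic as well.

\begin{theo}\label{thmA}
Part {\rm i)} of the main result holds.
\end{theo}

\begin{proof}
A finite sum of homogeneous distributions that vanishes on $\varpi^{-n}\Omega$ for all $\Omega$ and all large $n$ is zero. This gives uniqueness. For existence we may assume $V$ irreducible. In view of \ref{construction}, it remains to show that $\mu_V$ is a sum of homogeneous distributions with degrees in $\mathcal D$. Equivalently, each sequence $(\mu_V(\varpi^{-n}\Omega))_{n\in\Z}$ must satisfy
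\[\Delta_0=\prod_{d\in\mathcal D}(1-q^{2d}w^2).\]

If $\operatorname{char}F=0$, then the invariant distributions supported on $\Nil$ are spanned by the finitely many nilpotent orbital integrals $\mu_O$, and $\mu_O$ is homogeneous of degree $\frac12\dim O$ \cite[\S3]{HC}. This proves the claim.

Suppose $\operatorname{char}F=p$. We may assume $\Omega=Y+L^\bullet$ with $Y\in\varpi^{-j}L^\bullet$. Apply \ref{close} with $n_1=c(m+j)+\deg\Delta+j$. The simple Hecke module $V^{K_{n_1}}$ corresponds to an irreducible representation $V'$ of $G'$. The spaces $V^{K_{n_1}}$ and $V'^{K'_{n_1}}$ are isomorphic as representations of $K/K_{n_1}\simeq K'/K'_{n_1}$. In particular $V'^{K'_m}\neq0$.

The character of $L/\varpi^jL$ defined by $Y$ corresponds to a character of $L'/\varpi'^jL'$, defined by some $Y'$. For $j\leq n\leq n_1-j$, the isomorphisms $K_n/K_{n+j}\simeq L/\varpi^jL$ given by division by $\varpi^n$ match their analogues over $F'$. So $\nu_n(Y)$ for $V$ equals $\nu_n(Y')$ for $V'$ in this range.

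The constant $c$ and the polynomial $\Delta$ are the same for $\G$ and $\G'$. By \eqref{range}, the sequences $\mu_V(\varpi^{-n}\Omega)$ and $\mu_{V'}(\varpi'^{-n}(Y'+L'^\bullet))$ agree at $\deg\Delta$ consecutive integers. Both satisfy $\Delta$, so they are equal. The second one satisfies $\Delta_0$ by the case of characteristic $0$.
\end{proof}

\section{The domain of validity}

\emph{Throughout this section, $\G$ splits over a tamely ramified Galois extension $E/F$ with group $\Gamma$, and $p$ is a torsion prime of neither $\G$ nor $\hat\G$.}

\subsection{Main result}

\alin{Triples}\label{triples}
Put $\gr_{x,j}=\g_{x,j}/\g_{x,j+}$ and $\gr^*_{x,j}=\g^*_{x,j}/\g^*_{x,j+}$. The spaces $\gr_{x,j}$ and $\gr^*_{x,-j}$ are dual. For $s>0$, the Moy--Prasad isomorphism $G_{x,s}/G_{x,s+}\simeq\gr_{x,s}$ is written $h\mapsto\bar h$. It turns commutators into brackets; see \cite{Ad}, \cite[Ch.~13]{KP}.

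A \emph{triple} $(x,s,X)$ consists of $x\in\B$, $s>0$ and $X\in\gr^*_{x,-s}$. We also view $X$ as a compact open subset of $\g^*$. It defines a character $\chi_X$ of $G_{x,s}$, whose idempotent we denote by $e_{x,s,X}$. The triple is \emph{degenerate} if $X$ meets $\Nil$. If $V$ has depth less than $s$ and contains $\chi_X$, then the triple is degenerate, by \cite[Thm.~5.2]{MP} and \cite[II.5]{Vi}.

Let $x\in\A$ and $\lambda\in X_*(\mathbf S)_\Q$. We write $\gr_{x,j}(i)$, $\gr_{x,j}(>i)$, etc., for the sums of $\lambda$-weight spaces. For $u\in\R$ and small $\eps>0$,
\begin{equation}\label{move}
\begin{aligned}
\g_{x+\eps\lambda,\,j+\eps u}&\ \text{ is the preimage in $\g_{x,j}$ of }\ \gr_{x,j}(\geq u),\\
\g_{x+\eps\lambda,\,(j+\eps u)+}&\ \text{ is the preimage in $\g_{x,j}$ of }\ \gr_{x,j}(>u).
\end{aligned}
\end{equation}
The same holds for $\g^*$, and for $G$ when $j>0$.

\alin{Mock logarithms}\label{mockdef}
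A \emph{mock logarithm} is a $G$-equivariant map $\kappa:G_{0+}\to\g$ such that $\kappa(1)=0$ and
\begin{equation}\label{mock}
\kappa(gh)-\kappa(g)\in\bar h\qquad\text{for all }x\in\B,\ s>0,\ g\in G_{x,0+},\ h\in G_{x,s},
\end{equation}
where $\bar h$ is viewed as a coset of $\g_{x,s+}$. An example is $g\mapsto g-1$ for $\GL_n$.

Such a map induces injections, hence bijections, $G_{x,0+}/G_{x,s}\to\g_{x,0+}/\g_{x,s}$. So it restricts to measure-preserving bijections $gG_{x,s}\to\kappa(g)+\g_{x,s}$. For an invariant distribution $\mu$ on $\g^*$, we define an invariant distribution on $G_{0+}$ by
\[(\hat\mu\circ\kappa)(f)=\mu(\widehat{\kappa_*f}).\]
By \eqref{mock}, for $g\in G_{x,0+}$,
\begin{equation}\label{fourier}
\text{the Fourier transform of }\kappa_*(g*e_{x,s,X})\text{ is }\ \psi(\langle\cdot,\kappa(g)\rangle)\,1_X.
\end{equation}

\begin{theo}\label{thmB}
Mock logarithms exist. If $\kappa$ is one and $V$ has finite length and depth at most $r$, then $\Theta_V=\hat\mu_V\circ\kappa$ on $G_{r+}$.
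\end{theo}

The proof is completed in \ref{proofB}.

\alin{Consequences of the hypotheses}\label{standard}
Since $E/F$ is tame, $\B$ is the set of $\Gamma$-fixed points of the building $\B(E)$ of $\G_E$. The filtrations over $F$ are the $\Gamma$-invariants of those over $E$. There is $\theta\in\OF_E$ of trace $1$, so the graded pieces over $F$ are also the $\Gamma$-invariants of those over $E$.

The hypothesis on $p$ has the following consequence (compare \cite[\S5]{Her}).
\begin{quote}
(S) Up to direct torus factors and central isogenies of degree prime to $p$, the split group $\G_E$ is a product of general linear groups and of simple groups for which $p$ is very good.
\end{quote}
Indeed, over $\Z_{(p)}$ the root datum factors the inclusion of the root lattice $\Lambda_r$ in the weight lattice $\Lambda_w$ as a split injection followed by a surjection. After adding trivial summands, every such factorization becomes $\Lambda_r\to\Lambda_r\oplus\Lambda_w\to\Lambda_w$ plus a trivial summand. So any two are stably isomorphic, and a product as in (S) provides one.

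Let $H$ be the split reductive group of the same root datum over the residue field of $E$, with Lie algebra $\h$. By (S), $\h\simeq\h^*$ equivariantly, and the theory of nilpotent orbits in good characteristic applies. We use the following facts about a nilpotent $X\in\h^*$; see \cite{Ke}, \cite[\S2]{Pr}, \cite[\S\S2, 5]{Ja} and \cite{Mc}.
\begin{itemize}
\item[(N1)] The stabilizers of $X$ and of the line through $X$ are smooth. The geometric orbit of $X$ is stable under scaling.
\item[(N2)] Let $X\neq0$. Call a rational cocharacter $\lambda$ \emph{optimal} if it has minimal norm subject to $X\in\h^*(\geq1)$. All optimal $\lambda$ define the same parabolic subgroup $P_X$. It contains the stabilizer of the line through $X$, and each of its maximal tori contains an optimal cocharacter.
\item[(N3)] If $\lambda$ is optimal and $X^{(1)}$ is the component of $X$ of weight $1$, then the stabilizer of $X^{(1)}$ in $\h$ lies in $\h(\geq0)$.
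\end{itemize}

\subsection{Degenerate triples}

\begin{lemma}\label{lefschetz}
There is a $G$-invariant function $\delta$ on degenerate triples, with values in $\{0,\dots,\dim\G\}$, such that the following holds. Every degenerate triple is $G$-conjugate to a triple $(x,s,X)$ with $x\in\A$, for which there are $\lambda\in X_*(\mathbf S)_\Q$ and a representative $\tilde X\in\g^*(1)$ of $X$ with the properties below. For $t>-s$ put $x_t=x-t\lambda$ and $s_t=s+t$, and let $X_t$ be the class of $\tilde X$ in $\gr^*_{x_t,-s_t}$.
\begin{itemize}
\item[\rm(a)] $\delta(X_t)=\delta(X)$.
\item[\rm(b)] The map $Z\mapsto\ad^*(Z)X_t$ is injective on $\gr_{x_t,j}(i)$ for all $j\in\R$ and $i<0$.
\item[\rm(c)] Every element of $X_t+\gr^*_{x_t,-s_t}(>1)$ is $G_{x_t,0}$-conjugate to $X_t$.
\item[\rm(d)] Every degenerate $X'\in X_t+\gr^*_{x_t,-s_t}(<1)$ with $\delta(X')\leq\delta(X)$ is $G_{x_t,0}$-conjugate to $X_t$.
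\end{itemize}
\end{lemma}

\begin{proof}
\emph{The function $\delta$.} Choose a split maximal torus $T$ of $\G_E$ whose apartment contains $x$, a Chevalley basis, and a uniformizer of $E$. They identify $\gr(E)_{x,j}$ with the sum of the weight spaces $\h_\alpha$, for $\alpha$ a root or $0$, such that $\alpha(x)\equiv j$ modulo $v(E^\times)$. This is compatible with brackets and duals. The resulting grading of $\h$ is the one by characters of a diagonalizable subgroup scheme $A$ of the maximal torus of $H$. The group $Z_H(A)^\circ$ is the reductive quotient at $x$ over $E$.

Thus $X$ becomes an $A$-eigenvector in $\h^*$. If $X$ is degenerate, it has a representative that annihilates the Lie algebra of a minimal parabolic subgroup $P'$. Some apartment of $P'$ contains $x$, so $X$ is unstable for $Z_H(A)^\circ$, hence nilpotent. Let $\delta(X)$ be the dimension of its $H$-orbit. By (N1) it is the sum, over $j\in\R/v(E^\times)$, of the ranks of the maps $Z\mapsto\ad^*(Z)X$ on $\gr(E)_{x,j}$. So it is independent of choices and $G$-invariant.

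\emph{The cocharacter.} If $X=0$, take $\lambda=0$ and $\tilde X=0$. Otherwise, fix a $\Gamma$-invariant metric on $\B(E)$. By Kempf's theorem \cite{Ke} for $Z_H(A)^\circ$, there is a unique shortest tangent vector $\lambda$ to $\B(E)$ at $x$ such that $X\subset\g^*(E)_{x+\eps\lambda,-s+\eps}$ for small $\eps>0$. By uniqueness it is fixed by $\Gamma$, so it is tangent to $\B$. After conjugating by $G$, we may assume $x\in\A$ and $\lambda\in X_*(\mathbf S)_\Q$. We then choose $T$ containing $\mathbf S_E$.

We claim that $\lambda$ is optimal for $H$. By (N1) and (N2), $A$ is contained in $P_X$. Since taking $A$-invariants is exact, every orbit map of $Z_H(A)^\circ$ in the fixed point scheme $(H/P_X)^A$ is surjective on tangent spaces. The orbits are therefore open, hence closed, hence complete. So $P_X\cap Z_H(A)^\circ$ is parabolic in $Z_H(A)^\circ$, and it contains a maximal torus of $H$. By (N2), $Z_H(A)^\circ$ contains a cocharacter that is optimal for $H$. The claim follows from the minimality of $\lambda$.

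\emph{Properties {\rm(a)}, {\rm(b)} and {\rm(c)}.} Let $X^{(1)}\in\gr^*_{x,-s}(1)$ be the leading component of $X$, and lift it to $\tilde X\in\g^*_{x,-s}$ of weight $1$. Under the identifications above, all the classes $X_t$ of $\tilde X$ become the same element $X^{(1)}$ of $\h^*$. So $\delta(X_t)$ is constant, and (b) follows from (N3).

By duality, (b) for $j=s_t$ shows that $Z\mapsto\ad^*(Z)X_t$ maps $\gr_{x_t,0}(i)$ onto $\gr^*_{x_t,-s_t}(i+1)$ for every $i>0$. Each $Z\in\gr_{x_t,0}(i)$ with $i\neq0$ is the leading term of an element $u_Z$ in the unipotent radical of the parabolic subgroup defined by $\operatorname{sgn}(i)\lambda$ in the reductive quotient of $G_{x_t,0}$. For $i>0$ and $X'\in X_t+\gr^*_{x_t,-s_t}(>1)$, we have $u_ZX'\equiv X'+\ad^*(Z)X_t$ modulo weights $>i+1$. Removing the components of $X'-X_t$ in increasing order of weight gives (c). In particular $X$ is conjugate to $X^{(1)}$. We replace $X$ by $X^{(1)}$, and (a) holds.

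\emph{Property {\rm(d)}.} Write $X'=X_t+\sum_{i<1}Y^{(i)}$, and let $i_0$ be the largest weight with $Y^{(i_0)}\neq0$. For a suitable integer $b>0$, the curve
\[\zeta\mapsto X_t+\sum_i\zeta^{b(1-i)}Y^{(i)}\]
is obtained from $X'$ by scaling and by the action of $b\lambda$. By (N1) it lies in the geometric orbit of $X'$ for $\zeta\neq0$. So $X_t$ lies in the closure of this orbit. As $\delta(X')\leq\delta(X_t)$, the two orbits coincide.

The lowest order term $Y^{(i_0)}$ of the curve is then tangent to the orbit at $X_t$. By (N1) it equals $\ad^*(Z)X_t$ for some $Z\in\h$. By homogeneity we may take $Z\in\gr(E)_{x_t,0}(i_0-1)$. Replacing $Z$ by $\sum_{\gamma\in\Gamma}\gamma(\theta Z)$, we may take $Z\in\gr_{x_t,0}(i_0-1)$. Then $u_{-Z}X'-X_t$ has only weights $<i_0$, and we conclude by induction.
\end{proof}

\subsection{Moving along rays}\label{rays}

Let $I\subset\R_{>0}$ be an interval, and let $\nu$ be a complex function on triples $(x,s,X)$ with $s\in I$. If $(x',s')$ is close to $(x,s)$, each $X'\in\gr^*_{x',-s'}$ is a disjoint union of cosets $X\in\gr^*_{x,-s}$, and $e_{x',s',X'}$ is the sum of the corresponding $e_{x,s,X}$. We call $\nu$ \emph{additive} if $\nu(x',s',X')=\sum_{X\subset X'}\nu(x,s,X)$ in this situation. Examples are $D(e_{x,s,X})$ and $\mu(X)$, for distributions $D$ on $G$ and $\mu$ on $\g^*$.

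\begin{prop}\label{rayprop}
Suppose that $\nu$ is additive, $G$-invariant, and zero on non-degenerate triples. If it vanishes on all triples with $s=s_0$ for one $s_0\in I$, then $\nu=0$.
\end{prop}

\begin{proof}
We argue by descending induction on $\delta$. Let $(x,s,X)$ be as in Lemma \ref{lefschetz}, and assume that $\nu$ vanishes on all degenerate triples with larger $\delta$. Put $\nu_t=\nu(x_t,s_t,X_t)$ for $s_t\in I$. By additivity and \eqref{move}, for small $\eps>0$,
\[\nu_{t-\eps}=\sum_{Y\in\gr^*_{x_t,-s_t}(>1)}\nu(x_t,s_t,X_t+Y),\qquad
\nu_{t+\eps}=\sum_{Y\in\gr^*_{x_t,-s_t}(<1)}\nu(x_t,s_t,X_t+Y).\]
By (c), all terms of the first sum equal $\nu_t$. By (d) and the induction hypothesis, each term of the second sum is $\nu_t$ or $0$, and the term $Y=0$ is $\nu_t$. So $\nu_{t\pm\eps}$ are positive multiples of $\nu_t$, and the vanishing of $\nu_t$ is locally constant in $t$. Since $\nu_t=0$ when $s_t=s_0$, we get $\nu_0=0$.
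\end{proof}

\subsection{Descent}\label{descent}

\begin{prop}\label{descentprop}
Let $r>0$, and let $D$ be an invariant distribution on $G_r$ such that:
\begin{itemize}
\item[\rm(1)] $D(g*e_{x,s,X})=0$ for all non-degenerate triples with $s\geq r$ and all $g\in G_{x,r}$;
\item[\rm(2)] for some $s_0\geq r$, we have $D(e_{x,s_0,X})=0$ for all $x$ and $X$.
\end{itemize}
Then $D=0$.
\end{prop}

\begin{proof}
By Proposition \ref{rayprop}, $D(e_{x,s,X})=0$ for all triples with $s\geq r$. For $s\geq r$, let $\mathcal F(x,s)$ be the space of measures on $G_{x,r}$ that are invariant under $G_{x,s+}$. It is spanned by the $g*e_{x,s,X}$ with $g\in G_{x,r}$ and $X\in\gr^*_{x,-s}$. We must show that $D$ vanishes on every $\mathcal F(x,s)$. This holds for $s=r$.

For $(x',s')$ close to $(x,s)$ we have $\mathcal F(x',s')\subset\mathcal F(x,s)$. So the set of pairs $(x,s)$ such that $D$ is non-zero on $\mathcal F(x,s)$ is closed. Suppose that it is non-empty. It is $G$-stable and $G\backslash\B$ is compact, so it contains a pair with $s$ minimal, and $s>r$. Choose $f=g*e_{x,s,X}$ in $\mathcal F(x,s)$ with $D(f)\neq0$. By (1) the triple is degenerate, and we may assume that it is as in Lemma \ref{lefschetz}.

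Conjugation by $u\in G_{x,s-r}$ multiplies $f$ by $\psi(\pm\langle X,[\bar u,\bar g]\rangle)$, where $\bar u\in\gr_{x,s-r}$ and $\bar g\in\gr_{x,r}$. Since $D$ is invariant and $D(f)\neq0$, these scalars are all $1$. Hence $\ad^*(\bar g)X=0$. As $X$ is homogeneous, (b) gives $\bar g\in\gr_{x,r}(\geq0)$.

Let $y=x+\eps\lambda$ with $\eps>0$ small. By \eqref{move}, $f$ is supported on $G_{y,r}$. Also $G_{y,(s-\eps)+}$ is the preimage of $\gr_{x,s}(>-1)$, on which $\chi_X$ is trivial because $X$ has weight $1$. Thus $f\in\mathcal F(y,s-\eps)$, which contradicts the minimality of $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{proofB}

\alin{Existence of a mock logarithm}
We use the construction of Bardsley and Richardson \cite{BR}; compare \cite[App.~C]{BKV}. First work over $E$, and require equivariance under the adjoint group.

Suppose that the Chevalley model has a representation $\pi$ over $\OF_E$ whose trace form is perfect on the Lie algebra. Let $\mathrm{pr}$ be the orthogonal projection from $\operatorname{End}(\pi)$ onto the Lie algebra, and set $\kappa(g)=\mathrm{pr}(\pi(g)-1)$. For $x$ in the standard apartment, filter $\operatorname{End}(\pi)\otimes E$ by weights in the same way as $\g(E)$. The map $\mathrm{pr}$ respects these filtrations. For $h\in\G(E)_{x,s}$, the element $\pi(h)-1$ has depth at least $s$ and leading term $d\pi(\bar h)$, as one checks on root groups and on the torus. Since
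\[\kappa(gh)-\kappa(g)=\mathrm{pr}\big(\pi(g)(\pi(h)-1)\big),\]
condition \eqref{mock} holds at $x$, and then everywhere by equivariance.

Such a $\pi$ exists for tori, for $\GL_n$, and for some member of each isogeny class of simple groups in very good characteristic. One takes the standard representation in classical types and the adjoint one in exceptional types \cite[I.5.3]{SpSt}. Mock logarithms pass to products and to direct factors. They also pass in both directions along central isogenies of degree prime to $p$, since these induce isomorphisms on Lie algebras and bijections on the sets $\G(E)_{0+}$, compatibly with filtrations. By (S), $\G_E$ has a mock logarithm $\kappa_E$. Then $\kappa(g)=\operatorname{Tr}_{E/F}(\theta\kappa_E(g))$ is a mock logarithm on $G_{0+}$.

\alin{The expansion}
Let $r'>r$, and let $D$ be the restriction of $\Theta_V-\hat\mu_V\circ\kappa$ to $G_{r'}$. Since $G_{r+}$ is the union of these open sets, it suffices to check the hypotheses of Proposition \ref{descentprop} for $D$.

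Hypothesis (1) holds for $\Theta_V$ by \ref{triples}. It holds for $\hat\mu_V\circ\kappa$ by \eqref{fourier}, because $\mu_V$ is supported on $\Nil$.

For (2), take $s_0=n$ a large integer. By invariance we may assume that $x$ lies in a fixed closed alcove. Then $X=\varpi^{-n}\Omega$ for some $\Omega\in\gr^*_{x,0}$, and these $\Omega$ form a finite set independent of $n$. For $n$ large, the Moy--Prasad isomorphism is induced by a chart, so $e_{x,n,X}=e_n(\Omega)$. By \ref{construction} and \eqref{fourier},
\[\Theta_V(e_{x,n,X})=\mu_V(X)=(\hat\mu_V\circ\kappa)(e_{x,n,X}).\]
This proves Theorem \ref{thmB}.\qed

\section{Sample applications}

\subsection{Growth of fixed vectors}

\begin{coro}\label{growth}
Let $\G$, $F$ and $p$ be arbitrary, and let $V$ be irreducible with $V^{K_m}\neq0$. There are $P_0,P_1\in\Q[T]$, of the same degree $d\in\mathcal D$, such that $\dim V^{K_n}=P_{n\bmod2}(q^n)$ for all $n\geq cm$. The component of $\mu_V$ of degree $d$ is a non-zero positive measure on $\Nil$.
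\end{coro}

\begin{proof}
Write $\mu_V=\sum_{d'}\mu_{d'}$ with $\mu_{d'}$ homogeneous of degree $d'$. Each $\mu_{d'}$ is a rational combination of dilates of $\mu_V$, so it takes rational values. For $n\geq cm$ and $n\equiv i\pmod2$ with $i\in\{0,1\}$, Theorem \ref{thmA} gives
\[\dim V^{K_n}=\sum_{d'}q^{d'(n-i)}\mu_{d'}(\varpi^{-i}L^\bullet).\]
Let $d$ be the largest degree that occurs in $\mu_V$. Then $\mu_d(\Omega)$ is the limit of $q^{-2dn}\Theta_V(e_{2n}(\Omega))$, so $\mu_d$ is positive. By homogeneity it has positive mass on every lattice. Hence $P_0$ and $P_1$ both have degree $d$.
\end{proof}

In particular, the Gelfand--Kirillov dimension $\lim_n\frac1n\log_q\dim V^{K_n}$ always exists and is an integer.

\subsection{Reduction to depth zero of germs}

\begin{theo}\label{depthzero}
Assume that $\G$ is tamely ramified and that $p$ is a torsion prime of neither $\G$ nor $\hat\G$. Let $V$ have finite length and depth at most $r$. There is a rational combination $W$ of irreducible complex representations of depth zero such that $\Theta_V=\Theta_W$ on $G_{r+}$.
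\end{theo}

\begin{proof}
Choose $\eps>0$ so small that each $G_{x,\eps+}$ contains some $G_{y,0+}$. This is possible because $G\backslash\B$ is compact. The idempotents $e_{x,\eps,X}$ form finitely many conjugacy classes, and they act by zero on irreducible representations of positive depth.

Let $f$ be a linear combination of them whose trace vanishes on all irreducible complex representations of depth zero. Then its trace vanishes on all irreducible complex representations. By the density theorem (\cite{Ka1}, and \cite{HL} in any characteristic), $f$ is killed by every invariant distribution on $G$. The set $G_\eps$ is open and closed \cite{AD}, so this applies to the restriction of $\hat\mu_V\circ\kappa$ to $G_\eps$, extended by zero.

By linear algebra and \eqref{fourier}, there is a combination $W$ of irreducible complex representations of depth zero with $\Theta_W(e_{x,\eps,X})=\mu_V(X)$ for all $x$ and $X$. These equations have rational coefficients, so $W$ can be taken rational. Proposition \ref{rayprop}, with $I=\R_{>0}$, gives $\Theta_W(e_{x,s,X})=\mu_V(X)$ for all triples. By Theorem \ref{thmB}, the same identity holds for $\Theta_V$ when $s>r$. So Proposition \ref{descentprop} applies to $\Theta_V-\Theta_W$ on $G_{r'}$ for every $r'>r$.
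\end{proof}

\subsection{Bad primes}

\begin{theo}\label{bad}
Assume that $\G$ is split adjoint and that $p$ is bad for $\G$. There is a complex combination $W$ of complex representations of finite length and depth zero such that $\mu_W=0$ and $\Theta_W\neq0$ on $G_{0+}$. If $\operatorname{char}F=0$, then $\Theta_W$ vanishes in a neighbourhood of the identity.
\end{theo}

Consequently, when $\operatorname{char}F=0$, there are no distributions $\Phi_O$ on $G_{0+}$ such that $\Theta_V=\sum_Oc_O(V)\Phi_O$ on $G_{0+}$ for all irreducible $V$ of depth zero. So the conjecture of Hales, Moy and Prasad fails, whatever substitute is used for the exponential.

\begin{proof}
Take $K=\G(\OF)$. Let $\mathbf M$ be a standard Levi subgroup that is minimal among those for which $p$ is bad. All Levi subgroups of $\G$ have connected centre. For such a group over $k$, the regular unipotent elements form a single rational conjugacy class if and only if $p$ is good. This follows from Lang's theorem and the description of their centralizer in \cite{Sp}, \cite[III.1]{SpSt}. So there is a class function $\varphi\neq0$ on $\mathbf M(k)$ that is supported on regular unipotent elements and has total sum $0$.

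\emph{Two properties of $\varphi$.} Let $\mathbf N_M$ be the unipotent radical of the negative Borel subgroup of $\mathbf M$. Let $\mathbf N_M^{(2)}$ be the subgroup generated by the root groups of height at least $2$. A regular unipotent element lies in a unique Borel subgroup, so $\varphi$ has sum $0$ on $\mathbf N_M(k)$. The torus $\mathbf S(k)$ permutes transitively the cosets of $\mathbf N^{(2)}_M(k)$ that contain regular elements. Hence
\begin{equation}\label{cosets}
\varphi\text{ has sum $0$ on every coset of }\mathbf N_M^{(2)}(k)\text{ in }\mathbf N_M(k).
\end{equation}

The constant term of $\varphi$ along a proper parabolic subgroup is a class function on its Levi quotient. It is supported on regular unipotent elements and has total sum $0$. By minimality of $\mathbf M$ these elements form one class, so the constant term vanishes. Thus $\varphi=\sum_\tau c_\tau\operatorname{tr}\tau$ is a combination of irreducible cuspidal characters.

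\emph{The representations.} Put $K^M=\mathbf M(\OF)$. Extend each $\tau$ to $Z(M)K^M$ by letting $\lambda(\varpi)$ act trivially for all central cocharacters $\lambda$. Let $\pi_\tau$ be the supercuspidal representation of $M$ compactly induced from this extension. Let $V_\tau$ be its parabolic induction to $G$ along the standard parabolic subgroup $Q$. We set $W=\sum c_\tau V_\tau$.

\emph{Vanishing of $\mu_W$.} Let $\chi$ be a character of $K^M_n/K^M_{2n}$, and let $\dot\varphi$ be the inflation of $\varphi$ to $K^M$, extended by zero. We use the Cartan decomposition of $M$ and argue as in \eqref{euler} and \eqref{integral}. The multiplicity of $\chi$ in $\sum c_\tau\pi_\tau$ is then a linear combination of integrals
\[\int_{N_M\cap K_n}\dot\varphi(t_\lambda^{-1}ut_\lambda)\,\chi'(u)^{-1}\,du,\]
with $\lambda$ dominant for $\mathbf M$ and $\chi'$ a $K^M$-conjugate of $\chi$.

The integrand is zero unless $a(\lambda)\geq n$ for every simple root $a$ of $\mathbf M$. In that case conjugation by $t_\lambda$ maps $\mathbf N_M(\OF)$ into $K_n$ and $\mathbf N_M^{(2)}(\OF)$ into $K_{2n}$. So the integral vanishes by \eqref{cosets}.

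Now $V_\tau|_K$ is induced from $\pi_\tau|_{Q\cap K}$. By Mackey's formula, the multiplicity in $W$ of a character of $K_n/K_{2n}$ is a sum of multiplicities of the kind just considered. It is therefore zero, and $\mu_W=0$.

\emph{Non-vanishing of $\Theta_W$.} By cuspidality, $\pi_\tau^{K_1^M}=\tau$. So the character of $\G(k)$ on $W^{K_1}$ is the Harish-Chandra induction of $\varphi$. A regular unipotent element $u\in\mathbf Q(k)$ lies in no other conjugate of $\mathbf Q$. Hence this character takes at $u$ the value of $\varphi$ at the image of $u$ in $\mathbf M(k)$. This value is non-zero for a suitable $u$. The preimage of $u$ in $K$ lies in the pro-$p$ radical of an Iwahori subgroup, so $\Theta_W\neq0$ on $G_{0+}$.

Finally, let $\operatorname{char}F=0$. By \cite{HC}, $\Theta_W$ agrees near the identity with $\hat\mu\circ\log$ for some combination $\mu$ of nilpotent orbital integrals. Then $\mu(\varpi^{-n}\Omega)=\Theta_W(e_n(\Omega))=0$ for every $\Omega$ and all large $n$. By homogeneity $\mu=0$.
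\end{proof}

\end{document}
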